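\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\oo}{\mathcal{O}}

\begin{document}

\title{A Closed Formula for the Disc Invariants of $\RP^n\subset\CP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the genus zero open Gromov-Witten potential of $\RP^n\subset\CP^n$, for every $n\geq2$, with arbitrary boundary and interior constraints, and equivariantly when $n$ is even. The potential is the Legendre transform of a series obtained from Givental's $J$-function by replacing integer degrees with half-integers. For even $n$ this sums Netser Zernik's fixed-point formula, and shows that his invariants satisfy the open WDVV equations. For real point constraints, the generating function is the inverse of a hypergeometric function. We deduce the signs and the exact asymptotics of these invariants in every dimension. In particular, we find the asymptotics of the Welschinger invariants of the plane with any fixed number of conjugate pairs.
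\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Netser Zernik \cite{NZ} computed the equivariant open Gromov-Witten invariants of $\RP^{2m}\subset\CP^{2m}$ by fixed-point localization. His formula is a sum over trees of rational functions in the torus weights. The number of trees grows with the degree, and the poles cancel only in the total, so the non-equivariant limit cannot be taken term by term. For odd $n$, Solomon and Tukachinsky \cite{ST1,ST2} defined invariants of $\RP^n\subset\CP^n$, and showed that the open WDVV equations determine them recursively. The corresponding recursion for Welschinger's invariants \cite{We} of the plane was found by Solomon \cite{So} and proved by Chen \cite{Ch}. Kosloff \cite{Ko} recently proved open WDVV equations with many boundary constraints in even dimensions. His Lagrangians are oriented, which excludes $\RP^{2m}$.

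In this paper we sum the trees and solve the recursions. The outcome is a single formula for all $n\geq2$, which is regular in the weights and treats all degrees at once. Its simplest case concerns the signed count $W_d=1,1,8,240,18264,\ldots$ of real rational plane curves of degree $d$ through $3d-1$ real points. It says that the two series
\begin{equation}\label{eq:plane}
\sum_{d\geq1}W_d\,\frac{s^{3d-2}}{(3d-2)!}\qquad\text{and}\qquad\sum_{r\geq0}(-1)^r\big((2r-1)!!\big)^3\frac{x^{3r+1}}{(3r+1)!}
\end{equation}
are inverse to each other under composition.

The formula also gives exact asymptotics. The strongest earlier results known to us are on the logarithmic scale. For the plane, Itenberg, Kharlamov and Shustin \cite{IKS} proved positivity and the estimate $3d\log d+O(d)$ for the logarithm, with at most three conjugate pairs of points. Brugall\'e and Mikhalkin \cite{BM} gave logarithmic asymptotics for $\RP^3$. For the analogous problem in the closed theory, see \cite{DI,GTX}.

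Two of the ideas we use have precedents. We linearize open WDVV by a Legendre transform. This is a form of the link between those equations and Landau-Ginzburg superpotentials studied by Alcolado \cite{Alc} and Almeida \cite{Alm}. Hypergeometric series in half-integer degrees appear in the disc count of Pandharipande, Solomon and Walcher \cite{PSW}. That count has no boundary constraints and uses positive degrees, whereas here nearly everything comes from the negative ones.

\subsection{Open Gromov-Witten invariants}\label{subsec:setup}

Fix $n\geq2$ and put $N=n+1$. If $n=2m$, we work equivariantly for the rank $m$ torus of \cite{NZ}. Its parameters are $\lambda=(\lambda_1,\ldots,\lambda_m)$, and the hyperplane class $H$ has weights
\[
\alpha_0=0,\qquad\alpha_i=\lambda_i,\qquad\alpha_{N-i}=-\lambda_i\qquad(1\leq i\leq m)
\]
at the fixed points $p_0,\ldots,p_n$. If $n$ is odd there are no parameters, and we set all $\alpha_a=0$. In both cases the cohomology of $\CP^n$ is $\cc[\lambda][H]/R(H)$, where $R(x)=\prod_{a=0}^n(x-\alpha_a)$.

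The potential is a series $F\in\cc[\lambda][[q,s,t_0,\ldots,t_n]]$. The variable $q$ records the degree $\beta\in H_2(\CP^n,\RP^n)=\zz$, the variable $s$ records boundary point constraints, and $t_j$ records interior constraints $H^j$. A closed curve of degree $d$ has weight $Q^d$, where $Q=\varepsilon q^2$. We write $cq$ for the value of $\partial_s^2F$ at $s=t=0$, so $c$ counts the degree one discs through two boundary points.
\begin{itemize}
\item For $n=2m$, $F$ is the series $F_{OGW}$ of \cite{NZ}, with $\eta_j$ renamed $t_j$. Here $\varepsilon=1$, and we will see that $c=2(-\sqrt{-1})^{m+1}$.
\item For odd $n$, $-F$ is the enhanced superpotential of \cite{ST2}; see \S\ref{subsec:odd}. Here $\varepsilon=(-1)^{N/2}$, and $c=\pm2$ according to the relative spin structure.
\end{itemize}
We use the grading
\[
\deg\lambda_i=1,\qquad\deg q=\tfrac N2,\qquad\deg s=\tfrac{1-n}2,\qquad\deg t_j=1-j,
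\]
in which $F$ is homogeneous of degree $\frac{3-n}2$. We put $\theta=\frac12q\partial_q$, so $\theta Q=Q$. Subscripts denote derivatives: $F_j=\partial_jF=\partial F/\partial t_j$ and $F_s=\partial F/\partial s$. The subscript $i\star j$ denotes the derivative along the big quantum product $H^i\star H^j$. In expressions such as $F_{s,i\star j}$, the structure constants are not differentiated.

\subsection{Statement of main results}

Let $J(t,z)=1+z^{-1}\sum t_jH^j+O(z^{-2})$ be the big $J$-function of $\CP^n$. Its value at $t=0$ is
\[
I=\sum_{d\geq0}\frac{Q^d}{\prod_{k=1}^dR(H+kz)}.
\]
With $\Theta=H+z\theta$, there is a unique expansion
\begin{equation}\label{eq:P}
J(t,z)=\sum_{j=0}^nP_j(t,z)\,\Theta^jI,\qquad P_j\in\cc[\lambda,Q,z^{-1}][[t]];
\end{equation}
see \S\ref{subsec:J}. We define the open counterpart of $I$ by replacing $H$ with $-z/2$ and summing over all integers:
\begin{equation}\label{eq:Io}
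I^o=q^{-1}\sum_{d\in\zz}Q^d\,\frac{\prod_{k\leq0}R\big((k-\frac12)z\big)}{\prod_{k\leq d}R\big((k-\frac12)z\big)}.
\end{equation}
Each quotient is a finite product, expanded in powers of $z^{-1}$ when $d>0$. We write $[z^e]$ for the coefficient of $z^e$, and $\one$ for the unit vector in the direction $t_0$.

\begin{thm}\label{thm:main}
Let $n\geq2$, and set
\begin{equation}\label{eq:G}
G(t)=-\frac1c\,[z^{-2}]\sum_{j=0}^nP_j(t,z)\,(z\theta)^jI^o\ \in\ \cc[\lambda,q^{\pm1}][[t]].
\end{equation}
Then $F$ is the Legendre transform of $G$. That is,
\begin{equation}\label{eq:legendre}
F(s,t)=G(t-p\one)+ps,
\end{equation}
where $p=p(s,t)$ is the unique series with $p(0,0)=0$ and $s=G_0(t-p\one)$.
\end{thm}

When $t_1=\cdots=t_n=0$, formula (\ref{eq:G}) reads
\begin{equation}\label{eq:Gsmall}
G=-\frac1{cq}\sum_{r\geq0}Q^{-r}\,[z^{-2}]\Big(e^{t_0/z}\prod_{k=0}^{r-1}R\big(-(k+\tfrac12)z\big)\Big).
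\end{equation}
For any fixed set of interior constraints, finitely many closed invariants enter (\ref{eq:G}). They give the open invariants of all degrees, with any number of boundary points.

The proof for even $n$ goes through the following result. To our knowledge it was available only in the non-equivariant case $n=2$.

\begin{thm}\label{thm:wdvv}
For even $n$, the equivariant potential satisfies $F_0=s$, $F_1=\theta F$, and the open WDVV equations
\begin{gather}
F_{ss}F_{ij}+F_{s,i\star j}=F_{si}F_{sj},\label{eq:W2}\\
F_{i\star j,k}+F_{ij}F_{sk}=F_{k\star j,i}+F_{kj}F_{si}.\label{eq:W1}
\end{gather}
\end{thm}

We now set $\lambda=0$. With the convention $(-1)!!=1$, define
\begin{align*}
\sigma(x)&=\sum_{r\geq0}(-1)^r\big((2r-1)!!\big)^N\frac{x^{Nr+1}}{(Nr+1)!},\\
\sigma_j(x)&=\sum_{r\geq0}(-1)^r\big((2r-1)!!\big)^N\big(r+\tfrac12\big)^j\frac{x^{Nr+j}}{(Nr+j)!}\qquad(0\leq j\leq n),
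\end{align*}
and let
\[
\chi(s)=\sum_{r\geq0}w_r\,\frac{s^{Nr+1}}{(Nr+1)!}
\]
be the compositional inverse of $\sigma$. For $l=(l_2,\ldots,l_n)$ put $\|l\|=\sum(j-1)l_j$. Let $\langle l\rangle_k$ be the value of $\partial_s^k\partial_t^lF$ at $s=t=\lambda=0$, $q=1$. This is the invariant with $k$ boundary points and $l_j$ constraints $H^j$, in the only degree allowed by the grading. Put $\eta=-\varepsilon(c/2)^N$, a root of unity.

\begin{thm}\label{thm:asym}
Let $n\geq2$.

(a) We have $\langle l\rangle_k=0$ unless $k=Nr+2+\|l\|$ for some $r\in\zz$. In the absence of interior constraints, $\langle0\rangle_{Nr+2}=c\,\eta^rw_r$.

(b) Every $w_r$ is a positive integer.

(c) The functions $\sigma$ and $\sigma_j$ continue analytically along the positive real axis. There $\sigma'$ has a smallest zero $x_*$, which is simple, and $\sigma_j(x_*)>0$ for $1\leq j\leq n$. Put
\[
\rho=\sigma(x_*),\qquad C=N\sqrt{\frac{\rho}{2\pi|\sigma''(x_*)|}}.
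\]
For fixed $l$ and $k=Nr+2+\|l\|\to\infty$,
\[
\langle l\rangle_k\ \sim\ c^{1+\|l\|}\eta^r\;C\,\frac{(k-1)!}{k^{3/2}\rho^{k-1}}\prod_{j=2}^n\Big(\frac{\sigma_j(x_*)\,k}{\rho}\Big)^{l_j}.
\]
\end{thm}

\begin{cor}\label{cor:welschinger}
Let $W_{d,l}$ be the Welschinger invariant of the plane for $3d-1-2l$ real points and $l$ conjugate pairs, and take $n=2$ above. Then $W_{d,0}=w_{d-1}$, which is (\ref{eq:plane}). For fixed $l$ and $d\to\infty$,
\[
W_{d,l}\ \sim\ C\,\frac{(3d-2)!}{(3d)^{3/2}\rho^{3d-2}}\Big(\frac{4\rho\,\sigma_2(x_*)}{3d}\Big)^l.
\]
In particular, for every $l$ we have $W_{d,l}>W_{d,l+1}>0$ once $d$ is large enough.
\end{cor}

Numerically, $\rho\approx2.568$ for $n=2$. We make no asymptotic claim when the number of interior constraints grows with the degree.

\subsection{Outline of proof}

Section \ref{sec:related} states the results we take from the literature. The main ones are the fixed-point formula of \cite{NZ} for even $n$, and the open WDVV equations of \cite{ST2} for odd $n$.

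In Section \ref{sec:resum} we prove Theorem \ref{thm:wdvv}. The trees in the fixed-point formula have two kinds of vertices. A Legendre transform in $s$ turns the tree sum into a sum of two terms, one for each kind. We show that both are \emph{linear} in the $J$-function, so they satisfy the quantum differential equation. Transforming back gives open WDVV.

In Section \ref{sec:closed} we treat both parities together. The linear equation has at most one solution with a given 1-jet at the origin, and the grading determines this jet. Checking that (\ref{eq:G}) is such a solution proves Theorem \ref{thm:main}.

Section \ref{sec:asym} proves Theorem \ref{thm:asym}. The coefficients of $\sigma$ alternate in sign. Nevertheless, $\chi$ satisfies an integro-differential equation in which every term is positive, and this equation also locates the singularities of $\chi$.

\section{Related Theories}\label{sec:related}

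\subsection{The $J$-function}\label{subsec:J}

We use the following standard facts \cite{G1}. The small quantum ring is $\cc[\lambda,Q][H]/(R(H)-Q)$, and $H^j$ is the $j$-th quantum power of $H$ for $j\leq n$. We have $J(0,z)=I$, and
\begin{equation}\label{eq:QDE}
z\partial_i\partial_jJ=\partial_{i\star j}J,\qquad z\partial_0J=J,\qquad z\partial_1J=\Theta J.
\end{equation}
Induction on $j$ gives
\begin{equation}\label{eq:jet}
z\partial_jJ|_{t=0}=\Theta^jI\qquad(0\leq j\leq n).
\end{equation}
By the grading, the Taylor coefficients of the structure constants of $\star$ lie in $\cc[\lambda,Q]$. So (\ref{eq:QDE}) expresses every derivative of $J$ at $t=0$ as a combination of the series (\ref{eq:jet}), with coefficients in $\cc[\lambda,Q,z^{-1}]$. These series are linearly independent, since $\Theta^jI\equiv H^j$ modulo $Q$. This proves (\ref{eq:P}).

\subsection{Descendent integrals of discs}

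Let $F^o_0(s_0;\tau_0,\tau_1,\ldots)$ be the generating function for the descendent integrals of discs of Pandharipande, Solomon and Tessler. We normalize it as in \cite{NZ}, with a factor $2^{(k-1)/2}$ for $k$ boundary points. By \cite[Theorems 1.2 and 1.4]{PST}, it is determined by the string equation
\begin{equation}\label{eq:string}
\frac{\partial F^o_0}{\partial\tau_0}=s_0+\sum_{i\geq0}\tau_{i+1}\frac{\partial F_0^o}{\partial\tau_i}
\end{equation}
and the formula
\begin{equation}\label{eq:PST}
F_0^o|_{\tau_0=0}=\sum_{l\geq0}\ \sum_{a_1,\ldots,a_l\geq1}2^{\frac{k-1}2}\,\frac{(k+l-2)!}{k!\,l!}\,s_0^k\prod_{i=1}^l\frac{\tau_{a_i}}{(2a_i-1)!!},
\end{equation}
where $k=3+2\sum(a_i-1)$. In particular, $F_0^o$ is odd in $s_0$.

\subsection{The fixed-point formula}\label{subsec:fp}

Let $n=2m$. Put $\Lambda=\lambda_1\cdots\lambda_m$, $\kk=\cc(\lambda)$ and $\mm=(q,t_0,\ldots,t_n)$. The constraint correlators of \cite{NZ} are the restrictions $Z_a(z)=zJ|_{p_a}$. Their coefficients in $q,t$ are rational functions of $z$. For $a\neq0$, they have no pole at a positive rational multiple of $\alpha_a$ \cite[Proposition 6 and Lemma 10]{NZ}.

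For $a\neq0$, put $\bar a=N-a$ and
\begin{align*}
C_{a,d}&=\frac{(-1)^dd^{2d-1}\prod_{b\neq0}\alpha_b}{(d!)^2\alpha_a^{2d}\prod_{b\neq0,a}\prod_{i=0}^d\big(\frac id\alpha_a-\alpha_b\big)}&&(d\geq1),\\
B_{a,d}&=\frac{(\sqrt{-1})^{m+1}d^{d-1}}{d!\,(2\alpha_a)^d\prod_{b\neq a,\bar a}\prod_{i=0}^{(d-1)/2}\big(\frac{2i-d}d\alpha_a-\alpha_b\big)}&&(d\geq1\text{ odd}).
\end{align*}
Define $\tau(z)=\sum_{i\geq0}\tau_iz^i$, with $\tau_i\in\mm$, and the two vertex functions $A,B$ by
\begin{align*}
\tau(z)&=t_0-\sum_{a\neq0}\sum_{d\geq1}\frac{C_{a,d}\,Q^dZ_a(\alpha_a/d)}{z+\alpha_a/d},\\
A(y)&=\Lambda^{-1}F_0^o(\Lambda y;\tau_0,\tau_1,\ldots),\\
B(x)&=\sum_{a\neq0}\sum_{d\text{ odd}}B_{a,d}\,q^dZ_a(2\alpha_a/d)\,e^{-dx/(2\alpha_a)}.
\end{align*}

\begin{thm}[{Netser Zernik \cite[Theorem 2 and Proposition 32]{NZ}}]\label{thm:NZ}
In $\kk[[q,s,t]]$ we have
\[
F=\sum_T\frac1{|\operatorname{Aut}T|}\prod_{v\text{ even}}A^{(\operatorname{val}v)}(s)\prod_{v\text{ odd}}B^{(\operatorname{val}v)}(0).
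\]
Here $T$ ranges over the trees whose vertices are labeled even or odd, such that each edge joins an even vertex to an odd one.
\end{thm}

\begin{rem}
This is the generating function of \cite[Theorem 2]{NZ} after its two shift operators have been applied. The sign of the exponent in $B$ is that of the edge factor in \cite[Lemma 28, Proposition 32 and Example 33]{NZ}. The minus sign is missing from the display in Theorem 2 there, which is derived from that proposition.
\end{rem}

The series $\tau$ is also the one that appears when $J$ itself is computed by localization \cite{G1}. Expanding at $z=0$, that computation gives
\begin{equation}\label{eq:cone}
Z_0(-z)=-z+\tau(z)-\sum_{k\geq2}\frac1{k!}\int_{\overline{\mathcal M}_{0,k+1}}\frac{\tau(\psi_1)\cdots\tau(\psi_k)}{z+\psi_{k+1}}.
\end{equation}
The identity is proved for generic weights. It persists for ours, because all its terms are regular there.

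The series of the form (\ref{eq:cone}) make up the Lagrangian cone of a point. By the closed string equation, multiplication by $e^{v/z}$ preserves this cone \cite{G2}, and it moves $\tau$ along the flow $d\tau_i/dv=\tau_{i+1}-\delta_{i0}$. Let $v\in\mm$ be the solution of $v=\sum\tau_iv^i/i!$. The new parameters $\tilde\tau_i$ then have $\tilde\tau_0=0$, so the integrals in (\ref{eq:cone}) vanish for dimension reasons. Together with (\ref{eq:string}), this gives
\begin{equation}\label{eq:shift}
e^{v/z}Z_0(-z)=-z+\sum_{a\geq1}\tilde\tau_az^a,\qquad F_0^o(s_0;\tau)=F_0^o(s_0;\tilde\tau)+vs_0.
\end{equation}

\subsection{Odd dimensions}\label{subsec:odd}

We collect the properties that will determine $F$.

\begin{defn}\label{def:admissible}
A series $F\in\cc[\lambda][[q,s,t]]$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] it is homogeneous of degree $\frac{3-n}2$;
\item[(ii)] $F|_{q=0}-t_0s\in\cc[\lambda]\,s^3$;
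\item[(iii)] $F_0=s$ and $F_1=\theta F$;
\item[(iv)] it satisfies (\ref{eq:W2});
\item[(v)] $F_{ss}|_{s=t=0}=cq$ for a nonzero constant $c$.
\end{enumerate}
\end{defn}

As Alcolado \cite{Alc} observed, an admissible series also satisfies (\ref{eq:W1}). Indeed, (\ref{eq:W2}) gives
\[
F_{ss}\big(F_{i\star j,k}+F_{ij}F_{sk}\big)=F_{si}F_{sj}F_{sk}-F_{s,i\star j\star k}.
\]
The right-hand side is symmetric in $i,j,k$, and $F_{ss}$ is not a zero divisor.

Let $n$ be odd. In \cite{ST2}, $H^j$ is lifted to the relative class $\Gamma_j=[\omega^j]$, and the enhanced superpotential $\overline\Omega$ is defined using the splitting that vanishes on the $\Gamma_j$. We set $F=-\overline\Omega$, with interior constraints $\Gamma_j$. Nothing is lost by this restriction, since the wall-crossing formula of \cite{ST2} trades the one remaining relative class for a boundary point. The sign $\varepsilon$ is the value of the class $w_{\mathfrak s}$ on a line, written multiplicatively. Here $w_{\mathfrak s}$ restricts to $w_2(T\RP^n)$.

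\begin{thm}[Solomon--Tukachinsky \cite{ST2}]\label{thm:ST}
For odd $n$, $F$ is admissible with $c=\pm2$.
\end{thm}

Properties (i)--(iii) are the degree, zero, unit and divisor axioms of \cite{ST2}. Property (iv) is the second equation of \cite[Corollary 1.6]{ST2}. Property (v) is the initial value in \cite[Theorem 10]{ST2}.

\section{Resummation}\label{sec:resum}

Throughout this section $n=2m$. We work in the ring $\kk((p^{1/2}))[[q,t]]$. The operator $\partial_p$ is invertible on the series that are odd in $p^{1/2}$. Hence $f(\partial_p^{-1})$ acts on them for every $f\in\kk((z))[[q,t]]$.

\subsection{The even vertices}

Modulo $\mm$ we have $A(y)\equiv\Lambda^2y^3/3$. So the equation $A'(y)=p$ has a unique solution $y\equiv p^{1/2}/\Lambda$. For this $y$, put $\widehat A(p)=A(y)-py$.

\begin{lem}\label{lem:even}
We have $\widehat A(p)=\Lambda^{-1}Z_0(-\partial_p^{-1})\,p^{1/2}$, where $Z_0$ is expanded at $z=0$.
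\end{lem}

\begin{proof}
Define $\varphi$ by
\[
s_0=\varphi-T(\varphi),\qquad T(\varphi)=\sum_{a\geq1}\frac{2^{a-1}\tilde\tau_a}{(2a-1)!!}\,\varphi^{2a-1}.
\]
Lagrange inversion gives
\[
\varphi^2=s_0^2+\sum_{l\geq1}\frac1{l!}\,\partial_{s_0}^{l-1}\big(2s_0T(s_0)^l\big).
\]
Term by term, this is the $s_0$-derivative of (\ref{eq:PST}) at $\tilde\tau$. By (\ref{eq:shift}), we get $A'(y)=v+\varphi^2$ for $s_0=\Lambda y$. So our solution $y$ corresponds to $\varphi=(p-v)^{1/2}$.

Now $\partial_p^{-a}(p-v)^{-1/2}=2^a(p-v)^{a-1/2}/(2a-1)!!$. Using (\ref{eq:shift}) again,
\begin{align*}
\Lambda y=\varphi-T(\varphi)&=-\tfrac12\Big(-\partial_p^{-1}+\sum_{a\geq1}\tilde\tau_a\partial_p^{-a}\Big)(p-v)^{-1/2}\\
&=-\tfrac12Z_0(-\partial_p^{-1})\,e^{v\partial_p}(p-v)^{-1/2}=-\tfrac12Z_0(-\partial_p^{-1})\,p^{-1/2}.
\end{align*}
Since $\partial_p\widehat A=-y$, the two sides of the asserted identity have the same $p$-derivative. Both are odd in $p^{1/2}$, because $A$ is odd. Hence they are equal.
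\end{proof}

\subsection{The open WDVV equations}

\begin{prop}\label{prop:even}
For $n=2m$, $F$ is admissible with $c=2(-\sqrt{-1})^{m+1}$.
\end{prop}

\begin{proof}
We first rewrite Theorem \ref{thm:NZ}. Let $p,y\in\kk[[q,s,t]]$ be the generating functions of the trees hanging from an edge, with top vertex even and odd respectively. They satisfy
\[
p=A'(s+y),\qquad y=B'(p).
\]
Trees with a marked even vertex, a marked odd vertex, or a marked edge are counted by $A(s+y)$, $B(p)$ and $py$, respectively. A tree has one more vertex than it has edges, so
\[
F=A(s+y)+B(p)-py.
\]
This expression is stationary in $p$ and $y$, and therefore $F_s=p$.

Modulo $\mm$ we have $y\equiv0$ and $p\equiv\Lambda^2s^2$. Choosing $p^{1/2}\equiv\Lambda s$ identifies $\kk((s))[[q,t]]$ with $\kk((p^{1/2}))[[q,t]]$. In the latter ring,
\[
\widehat F:=F-sp=\widehat A(p)+B(p).
\]
By Lemma \ref{lem:even}, $\widehat F=\lc(zJ)$, where
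\[
\lc(f)=\Lambda^{-1}f|_{p_0}(-\partial_p^{-1})\,p^{1/2}+\sum_{a\neq0}\sum_{d\text{ odd}}B_{a,d}\,q^d\,f|_{p_a}(2\alpha_a/d)\,e^{-dp/(2\alpha_a)}.
\]

The map $\lc$ is $\kk[[q,t]]$-linear and commutes with the derivatives $\partial_j$ at fixed $p$. It also satisfies
\[
\lc(z^{-1}f)=-\partial_p\lc(f),\qquad\lc(z^{-1}\Theta f)=\theta\lc(f).
\]
For the second identity, note that $H|_{p_0}=0$, while in the term $(a,d)$ we have $\alpha_a/z=d/2$ and $\theta q^d=\frac d2q^d$. Applying $\lc$ to (\ref{eq:QDE}), we obtain
\begin{equation}\label{eq:hat}
\widehat F_{ij}=-\widehat F_{p,i\star j},\qquad\widehat F_0=-\widehat F_p,\qquad\widehat F_1=\theta\widehat F.
\end{equation}

We return to the variable $s$. We have $\widehat F_p=-s$, $\widehat F_j=F_j$ and $\theta\widehat F=\theta F$. So the last two equations in (\ref{eq:hat}) give (iii). Differentiating $F_i=\widehat F_i$ gives
\[
F_{si}=\widehat F_{pi}F_{ss},\qquad F_{ij}=\widehat F_{ij}+\widehat F_{pi}F_{sj}.
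\]
Hence $F_{ss}F_{ij}=-F_{s,i\star j}+F_{si}F_{sj}$, which is (iv). These identities hold in $\kk((s))[[q,t]]$, and so in its subring $\cc[\lambda][[q,s,t]]$.

Property (i) is part of the definition of $F$ in \cite{NZ}. For (ii), at $q=0$ we have $B=0$ and $\tau=t_0$, so $F=t_0s+\Lambda^2s^3/3$. For (v), the part of $F|_{t=0}$ that is linear in $q$ is that of $B(\Lambda^2s^2)$. Thus the coefficient of $qs^2$ is
\[
-\Lambda^2\sum_{a\neq0}B_{a,1}=(\sqrt{-1})^{m+1}\sum_{i=1}^m\frac{\Lambda^2}{\lambda_i^2\prod_{j\neq i}(\lambda_i^2-\lambda_j^2)}=(-\sqrt{-1})^{m+1}.
\]
The last equality holds because the residues of $1/\big(u\prod_j(u-\lambda_j^2)\big)$ sum to zero. By (i) and (ii), no other term contributes to $F_{ss}$ at $s=t=0$.
\end{proof}

Theorem \ref{thm:wdvv} follows from Proposition \ref{prop:even} and the remark after Definition \ref{def:admissible}.

\section{The Closed Formula}\label{sec:closed}

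We now allow any $n\geq2$. By Theorem \ref{thm:ST} and Proposition \ref{prop:even}, $F$ is admissible, and we use nothing else about it. Put $S=\cc[\lambda,q^{\pm1}]$. By homogeneity, $F\in S[[s,t]]$.

\subsection{A linear system}

Consider the following conditions on a series $U\in S[[t]]$:
\begin{gather}
U_{ij}=U_{0,i\star j},\qquad U_1=\theta U,\label{eq:linear}\\
U(0)=0,\qquad U_j(0)=0\quad(j<n),\qquad U_n(0)=-\frac{2Q}{cq}.\label{eq:initial}
\end{gather}

\begin{lem}\label{lem:unique}
At most one $U\in S[[t]]$ satisfies (\ref{eq:linear}) and (\ref{eq:initial}).
\end{lem}

\begin{proof}
Suppose two solutions differ. Let $V$ be the nonzero part of lowest order in $t$ of their difference. Its order is at least two. The lowest order terms of (\ref{eq:linear}) give $V_1=0$ and $V_{ij}=V_{0,i\star j}$, where $\star$ is now the small quantum product. Taking $i=1$, we get $V_{0,1\star j}=0$ for all $j$.

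The class $H$ is invertible in the small quantum ring over $S$, since $R(H)=Q$ and $x$ divides $R(x)$. Hence $V_{0j}=0$ for all $j$. But then all second derivatives of $V$ vanish, a contradiction.
\end{proof}

\begin{lem}\label{lem:crit}
There is a unique $s(t)\in S[[t]]$ with $s(0)=0$ and $F_s(s(t),t)=0$. The critical value $U(t)=F(s(t),t)$ satisfies (\ref{eq:linear}) and (\ref{eq:initial}).
\end{lem}

\begin{proof}
At $s=t=0$, the series $F$, $F_s$ and $F_j$ are divisible by $q$, by (ii). Their degrees are $\frac{3-n}2$, $1$ and $j-\frac{n-1}2$. These are all smaller than $\deg q=\frac{n+1}2$, except for the degree of $F_n$, which equals it. So they all vanish there, except that $F_n=\kappa q$ for a constant $\kappa$.

Evaluate (\ref{eq:W2}) with $(i,j)=(1,n)$ at $s=t=\lambda=0$. By (iii), we have $F_{1n}=\kappa q/2$, $F_{s,1\star n}=Q$ and $F_{s1}=\theta F_s=0$. Thus $c\kappa q^2/2+Q=0$.

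Since $cq$ is a unit of $S$, the implicit function theorem gives $s(t)$. At $s=s(t)$ we have $U_j=F_j$ and $\theta U=\theta F$. This proves (\ref{eq:initial}) and $U_1=\theta U$. Differentiating once more and using $F_0=s$, we find
\[
U_{ij}=F_{ij}-\frac{F_{si}F_{sj}}{F_{ss}},\qquad U_{0j}=-\frac{F_{sj}}{F_{ss}}.
\]
So $U_{ij}=U_{0,i\star j}$ is (\ref{eq:W2}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The term of index $d$ in $I^o$ has $z$-degree $-Nd$. For $d\leq0$ it is a polynomial divisible by $z^{|d|}$. So only finitely many $d$ contribute to each Taylor coefficient of (\ref{eq:G}), and $G\in S[[t]]$.

Let $M$ be the free $S[z^{\pm1}]$-module with basis $\Theta^jI$, $0\leq j\leq n$. Define a linear map $\iota$ on $M$ by $\iota(\Theta^jI)=(z\theta)^jI^o$. Directly from the definitions,
\[
R(\Theta)I=QI,\qquad R(z\theta)I^o=QI^o.
\]
Hence $M$ is stable under $\Theta$, and $\iota\circ\Theta=z\theta\circ\iota$. By (\ref{eq:P}), we have $J\in M[[t]]$ and $G=-c^{-1}[z^{-2}]\,\iota(J)$. Equations (\ref{eq:QDE}) give $J_{ij}=J_{0,i\star j}$ and $J_1=z^{-1}\Theta J$. So $G$ satisfies (\ref{eq:linear}).

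Next, $G(0)=-c^{-1}[z^{-2}]I^o=0$, since $N\geq3$. By (\ref{eq:jet}), $G_j(0)=-c^{-1}[z^{-1}](z\theta)^jI^o$. Here the terms with $d\leq0$ are polynomials in $z$, and a term with $d\geq1$ has degree $j-Nd$. So only $j=n$, $d=1$ contributes, and
\[
G_n(0)=-\frac Q{cq}\,[z^{-1}]\frac{(z/2)^n}{R(z/2)}=-\frac{2Q}{cq}.
\]
By Lemmas \ref{lem:unique} and \ref{lem:crit}, $G$ is the critical value of $F$ in $s$.

Finally, $F_0=s$ means that $F(s,t)-ps=F(s,t-p\one)$. For $p=F_s(s,t)$, the right-hand side is critical in $s$. Hence it equals $G(t-p\one)$, and $G_0(t-p\one)=F_0=s$. This equation determines $p$, because $G_{00}(0)=-1/(cq)$ is a unit.
\end{proof}

\subsection{Examples and applications}\label{subsec:examples}

\begin{proof}[Proof of Theorem \ref{thm:asym}(a)]
The $P_j$ are even in $q$ and $I^o$ is odd, so $G$ is odd in $q$. By (\ref{eq:legendre}), $F$ is odd under $(s,q)\mapsto(-s,-q)$. Thus a nonzero term $q^\beta s^kt^l$ has $k-1-\beta=2r$ for some $r\in\zz$. At $\lambda=0$, the grading then gives $k=Nr+2+\|l\|$.

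Set $\lambda=0$ and $q=1$, and choose $\xi$ with $\xi^N=-2^N\varepsilon$. Since $R(x)=x^N$, we have $J_{0j}=z^{-2}e^{t_0/z}\Theta^jI$ on the $t_0$-axis. So (\ref{eq:G}) gives
\begin{equation}\label{eq:sigmaG}
c\,G_0(-\xi x\one)=\xi\sigma(x),\qquad c\,G_{0j}(-\xi x\one)=-\xi^j\sigma_j(x).
\end{equation}
By the first identity and Theorem \ref{thm:main}, $F_s(s,0)=\xi\chi(cs/\xi)$. As $c^N/\xi^N=\eta$, this proves (a).
\end{proof}

\begin{example}
Lagrange inversion gives, for $r\geq1$,
\[
w_r=\sum_{j=1}^r(-1)^{r+j}\frac{(Nr+j)!}{j!}\sum_{\substack{r_1+\cdots+r_j=r\\r_i\geq1}}\ \prod_{i=1}^j\frac{\big((2r_i-1)!!\big)^N}{(Nr_i+1)!}.
\]
For the plane, we recover
\[
w_2=35-27=8,\qquad w_3=5775-8910+3375=240,\qquad w_4=18264.
\]
For $n=3$ we get $w_0,\ldots,w_3=1,1,45,14589$. These are the absolute values of the Welschinger invariants of $\RP^3$ in degrees $1,3,5,7$, as they must be by \cite{ST1}.
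\end{example}

\begin{example}
For $n=2$, formula (\ref{eq:Gsmall}) gives the equivariant invariants
\[
F(s,0)=-qs^2+\frac{\lambda_1^2s^3}3-\frac{q^2s^5}{60}-\frac{\lambda_1^2qs^6}{24}+O(s^7).
\]
The same terms can be computed directly from Theorem \ref{thm:NZ}. For instance, the coefficient of $q^2s^5$ is $\frac14-\frac4{15}$. The first summand comes from the tree with two odd vertices, and the second from a single even vertex.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:welschinger}, assuming Theorem \ref{thm:asym}]
Take $n=2$ and $\lambda=0$, so $c=-2$ and $\eta=1$. Write
\[
F=t_0s+\sum_{d\geq1,\,l\geq0}(-2)^{1-l}\,V_{d,l}\,q^de^{dt_1/2}\,\frac{s^k}{k!}\frac{t_2^l}{l!},\qquad k=3d-1-2l\geq0.
\]
By (v) and (\ref{eq:initial}), $V_{1,0}=V_{1,1}=1$. Let $\Phi=\sum_{d\geq1}N_dQ^de^{dt_1}t_2^{3d-1}/(3d-1)!$, where $N_d$ are Kontsevich's numbers. Equation (\ref{eq:W2}) for $i=j=1$, and equation (\ref{eq:W1}) for $i=j=1$, $k=2$, read
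\begin{align*}
F_{s2}&=F_{s1}^2-F_{ss}F_{11}-\Phi_{111}F_{s1}-\Phi_{112},\\
F_{22}&=F_{12}F_{s1}-F_{11}F_{s2}+\Phi_{112}F_{11}-\Phi_{111}F_{12}.
\end{align*}
Their coefficients are exactly Solomon's two recursions for the numbers $V_{d,l}$, in the form displayed in \cite[\S3]{CZ}. The $W_{d,l}$ satisfy these recursions, and are determined by them and by $W_{1,0}=W_{1,1}=1$ \cite{Ch,CZ}. So $V_{d,l}=W_{d,l}$. The corollary now follows by substituting $k=3d-1-2l$ in Theorem \ref{thm:asym}.
\end{proof}

\section{Positivity and Asymptotics}\label{sec:asym}

We prove parts (b) and (c) of Theorem \ref{thm:asym}. Put $h=N/2$ and $\gamma=h^{-N}$.

\subsection{Positive kernels}

Let $D=\frac12(x\partial_x-y\partial_y)$, and define homogeneous polynomials
\[
K_j(x,y)=\Big(D+\frac{n-j}2\Big)^j\frac{(x-y)^{j-1}}{(j-1)!}\quad(1\leq j\leq n),\qquad K=DK_n.
\]

\begin{lem}\label{lem:kernel}
As polynomials in $x-y$ and $y$, the $K_j$ and $K$ have non-negative coefficients, and the coefficient of the pure power of $x-y$ is positive. Moreover,
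\begin{align}
N^j\sigma_j(x)&=x^j\sigma'(x)+\int_0^xK_j(x,y)\,\sigma'(y)\,dy,\label{eq:Kj}\\
(1+\gamma x^N)\sigma''(x)+\gamma hx^n\sigma'(x)&=-\gamma\int_0^xK(x,y)\,\sigma'(y)\,dy.\label{eq:K}
\end{align}
\end{lem}

\begin{proof}
The derivation $2D$ exchanges $x-y$ and $x+y$. So the kernels have non-negative coefficients in these two variables, and hence in $x-y$ and $y$. The binomial theorem gives
\[
K_j=\sum_{i=1}^j\frac{(-1)^{i-1}(h-i)^j}{(i-1)!\,(j-i)!}\,x^{j-i}y^{i-1}.
\]
The same formula with $j=n$, and with $(h-i)^N$ in the numerator, gives $K$. Setting $y=0$ and using $h>1$ completes the proof of the first claim.

By partial fractions, for $\mu\geq0$ we have
\begin{align*}
\int_0^xK_j(x,y)\,y^\mu\,dy&=\Big(\frac{(\mu+h)^j}{(\mu+1)\cdots(\mu+j)}-1\Big)x^{\mu+j},\\
\int_0^xK(x,y)\,y^\mu\,dy&=\Big(\frac{(\mu+h)^N}{(\mu+1)\cdots(\mu+n)}-(\mu+h)\Big)x^{\mu+n}.
\end{align*}
In the second line, the polynomial part of the quotient is $\mu+Nh-nN/2=\mu+h$.

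Write $\sigma'=\sum(-1)^ra_rx^{Nr}$, and take $\mu=Nr$. The first line gives (\ref{eq:Kj}), since $\mu+h=N(r+\frac12)$. The second line gives (\ref{eq:K}), since
\[
(\mu+N)\,a_{r+1}=\frac{\gamma\,(\mu+h)^N}{(\mu+1)\cdots(\mu+n)}\,a_r.\qedhere
\]
\end{proof}

Equation (\ref{eq:K}) is a linear differential system for $\sigma'$ and the integrals $\int_0^xy^i\sigma'(y)\,dy$. It is singular only where $\gamma x^N=-1$. So $\sigma$ continues analytically along $[0,\infty)$, and by (\ref{eq:Kj}) so does each $\sigma_j$.

\begin{proof}[Proof of Theorem \ref{thm:asym}(b)]
Define $Y(s)$ by
\begin{equation}\label{eq:Y}
(1-Y)\,\chi'^2=1+\gamma\chi^N.
\end{equation}
Thus $1-Y$ is the value of $(1+\gamma x^N)\sigma'(x)^2$ at $x=\chi(s)$, and $Y(0)=0$. Differentiating this expression and using (\ref{eq:K}), we get
\begin{equation}\label{eq:Yprime}
Y'(s)=2\gamma s\int_0^1K\big(\chi(s),\chi(us)\big)\,du.
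\end{equation}
In particular, $Y=y_Ns^N+\cdots$ with $y_N>0$. Differentiating (\ref{eq:Y}) gives
\begin{equation}\label{eq:positive}
\chi''=\gamma h\chi^n+Y\chi''+\tfrac12Y'\chi'.
\end{equation}

For $0\leq u\leq1$, the coefficients of $\chi(us)$ and of $\chi(s)-\chi(us)$ are non-negative multiples of those of $\chi$. By Lemma \ref{lem:kernel}, the coefficient of $s^{e-2}$ on the right of (\ref{eq:positive}) is therefore a polynomial, with non-negative coefficients, in the coefficients of $\chi$ of order less than $e$. By induction, $\chi$ and $Y$ have non-negative coefficients. For $e>N$, the term $\gamma h\chi^n$ contributes at least $\gamma h\,[s^{e-N}]\chi$. So $w_r>0$ for all $r$.

Finally, the derivatives of $\sigma$ at $0$ are integers and $\sigma'(0)=1$. Repeatedly differentiating $\sigma(\chi(s))=s$ shows that the $w_r$ are integers.
\end{proof}

\subsection{The dominant singularities}

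\begin{prop}\label{prop:sing}
The function $\sigma'$ has a smallest positive zero $x_*$. We have $\sigma''(x_*)<0$, and $\sigma_j(x_*)>0$ for $1\leq j\leq n$. Put $\rho=\sigma(x_*)$. For some $\rho'>\rho$, $\chi$ extends holomorphically to
\[
\Omega=\big\{|s|<\rho'\big\}\setminus\big\{s:s^N\in[\rho^N,\infty)\big\}.
\]
Near $\rho$ it is a convergent power series in $(\rho-s)^{1/2}$, beginning with
\begin{equation}\label{eq:sqrt}
\chi(s)=x_*-b\,(\rho-s)^{1/2}+\cdots,\qquad b=\big(2/|\sigma''(x_*)|\big)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
For the moment, let $\rho>0$ denote the radius of convergence of $\chi$. By (\ref{eq:Yprime}), $Y$ converges in the same disc. By (\ref{eq:Y}), $Y<1$ on $[0,\rho)$. Since $Y\geq y_Ns^N$ there, $\rho$ is finite.

We claim that $\chi$ is bounded on $[0,\rho)$. By convexity, $\chi(us)\leq\chi(s)/2$ for $u\leq\frac12$. So Lemma \ref{lem:kernel} and (\ref{eq:Yprime}) give $Y'\geq\delta s\chi^{n-1}$ for some $\delta>0$. Hence
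\[
-2\big(\sqrt{1-Y}\big)'=\frac{Y'\chi'}{\sqrt{1+\gamma\chi^N}}\geq\frac{\delta s\,\chi^{n-1}\chi'}{\sqrt{1+\gamma\chi^N}}.
\]
The left-hand side is integrable on $[0,\rho)$. On the other hand, $\int^\infty x^{n-1-N/2}dx$ diverges for $n\geq2$. This proves the claim. As their coefficients are non-negative, $\chi$ and $Y$ extend continuously to the closed disc, and $|Y|\leq1$ there.

Put $V=\chi'\sqrt{1-Y}$ and $M_i=\int_0^s\chi^i$. By (\ref{eq:Yprime}) and (\ref{eq:positive}),
\[
\chi'=\frac V{\sqrt{1-Y}},\qquad V'=\frac{\gamma h\chi^n}{\sqrt{1-Y}},\qquad M_i'=\chi^i,
\]
and $Y'$ is a polynomial in $\chi,M_0,\ldots,M_{n-1}$. Consider a boundary point of the disc at which $Y\neq1$. All the unknowns have limits there, and the system is holomorphic near the limiting values. By Cauchy's existence theorem, $\chi$ extends holomorphically across that point.

By Pringsheim's theorem, $\rho$ is a singular point of $\chi$, so $Y(\rho)=1$. Now $Y$ is a series in $s^N$ with non-negative coefficients, and $y_N>0$. So $Y(s)\neq1$ whenever $|s|=\rho$ and $s^N\neq\rho^N$. Thus the only singular points on the circle are the $N$ rotations of $\rho$.

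Put $x_*=\chi(\rho)$. The identity $\sigma(\chi(s))=s$ continues along $[0,\rho]$, so $\sigma(x_*)=\rho$. By (\ref{eq:Y}), $\sigma'>0$ on $[0,x_*)$ and $\sigma'(x_*)=0$. Then (\ref{eq:K}) gives $\sigma''(x_*)<0$, and (\ref{eq:Kj}) gives $\sigma_j(x_*)>0$. Inverting $\sigma$ near this simple critical point gives (\ref{eq:sqrt}). Since $\chi(s)/s$ is a function of $s^N$, the other singular points are of the same type. The extension to $\Omega$ follows by compactness of the circle.
\end{proof}

\subsection{Interior constraints}

Set $\lambda=0$ and $q=1$, and take $\xi$ as in \S\ref{subsec:examples}. Define
\[
\chi_l(s)=\partial_t^l\big|_{t=0}\ \xi^{-1}F_s\big(\xi s/c;\,0,0,\xi^{-1}t_2,\ldots,\xi^{1-n}t_n\big).
\]
Then $\chi_0=\chi$, and for $k=Nr+2+\|l\|$ we have
\begin{equation}\label{eq:coeff}
\langle l\rangle_k=c^{1+\|l\|}\eta^r\,(k-1)!\;[s^{k-1}]\chi_l.
\end{equation}

\begin{lem}\label{lem:domain}
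Every $\chi_l$ extends holomorphically to $\Omega$.
\end{lem}

\begin{proof}
Let $\oo$ be the ring of series in $s$ that extend holomorphically to $(\xi/c)\Omega$. This domain is star-shaped, so $\oo$ is closed under integration as well as differentiation. By homogeneity, $\theta$ acts on each $t$-Taylor coefficient of $F$ as a combination of $1$ and $s\partial_s$. We show that all $t$-derivatives of $F$ at $t=0$ lie in $\oo$.

By Proposition \ref{prop:sing}, this holds for $F$, and hence for $F_1=\theta F$. At $t=0$ and for $1\leq j<n$, equation (\ref{eq:W2}) reads
\[
F_{s,j+1}=(\theta F_s)F_{sj}-F_{ss}\,\theta F_j.
\]
So it holds for all first derivatives, by induction on $j$.

Suppose it holds up to order $e\geq1$. By (iii), it then holds for the derivatives of order $e+1$ that contain an index $0$ or $1$. For $1\leq j<n$, equation (\ref{eq:W1}) gives
\[
F_{1\star j,k}=F_{k\star j,1}+F_{kj}F_{s1}-F_{1j}F_{sk}.
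\]
Apply a $t$-derivative $\partial^\nu$ of order $e-1$, and set $t=0$. This expresses $\partial^\nu F_{j+1,k}$ as a polynomial in $\partial^\nu F_{jk}$ and in series already known to lie in $\oo$. Induction on $j$ completes the step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}(c)]
The statements about $x_*$ are in Proposition \ref{prop:sing}. By Theorem \ref{thm:main} and (\ref{eq:sigmaG}), the series $x=\sum\chi_l(s)\,t^l/l!$ solves
\[
\sigma(x)=s+E(x,t),\qquad E=\sum_{j=2}^nt_j\sigma_j(x)+O(t^2).
\]
The Taylor coefficients of the $P_j$, other than the constant term, are polynomials in $z^{-1}$ divisible by $z^{-1}$. So by (\ref{eq:G}), each $t$-coefficient of $E$ is a finite linear combination of the $\sigma_j$ and their derivatives. In particular, it is analytic along $[0,x_*]$.

Lagrange inversion gives
\[
x=\chi(s)+\sum_{e\geq1}\frac1{e!}\,\partial_s^{e-1}\big(\chi'(s)\,E(\chi(s),t)^e\big).
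\]
Put $L=\sum l_j$. Only the terms with $e\leq L$ contribute to $\chi_l$. For $L\geq1$, the term $e=L$ contributes $\partial_s^{L-1}\big(\chi'\prod\sigma_j(\chi)^{l_j}\big)$. This expression for $\chi_l$ continues along $[0,\rho)$, and then to a neighborhood of $\rho$ in $\Omega$. By (\ref{eq:sqrt}), in that neighborhood
\[
\chi_l(s)=\prod_j\sigma_j(x_*)^{l_j}\cdot\partial_s^L\big(x_*-b(\rho-s)^{1/2}\big)+O\big(|\rho-s|^{1-L}\big).
\]
This also holds for $L=0$.

By Lemma \ref{lem:domain}, we may apply the transfer theorems of singularity analysis \cite[Theorems VI.3 and VI.5]{FS}. By part (a), the $N$ singular points contribute equally to $[s^{k-1}]\chi_l$ when $k\equiv2+\|l\|$ modulo $N$. Therefore
\[
[s^{k-1}]\chi_l\ \sim\ N\,\frac{b\sqrt\rho}{2\sqrt\pi}\;k^{-3/2}\rho^{1-k}\prod_j\Big(\frac{\sigma_j(x_*)\,k}\rho\Big)^{l_j}.
\]
The constant in front equals $C$, and (\ref{eq:coeff}) completes the proof.
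\end{proof}

\end{document}
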